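\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{contract}{Contract}
\newtheorem{remark}{Remark}
\newtheorem{problem}{Problem}
\newtheorem{definition}{Definition}
\newtheorem*{restated}{Theorem~\ref{thm:main}}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Solve}{\mathsf{Solve}}
\newcommand{\Project}{\mathsf{Project}}
\newcommand{\Amplify}{\mathsf{Amplify}}
\newcommand{\ThinLabel}{\mathsf{ThinLabel}}
\newcommand{\Oracle}{\mathsf{Oracle}}
\setlist{nosep,leftmargin=*}

\title{A Quasipolynomial Algorithm for Contractions in Polyhedral Norms}
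\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that an $\eps$-approximate fixed point of a nonexpansive self-map of a convex set of unit diameter can be found in $(m\log(1/\eps))^{O(\log m)}$ steps, for every norm whose unit ball is a polytope with $m$ facets. One evaluation of the map tells us only that one particular facet does not carry the largest error, and a recursive voting scheme amplifies this one-sided signal. The same scheme solves tropical linear feasibility in quasipolynomial time from a separation oracle alone.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $\norm{\cdot}$ be a \emph{polyhedral norm} on $\R^d$, that is,
\[
  \norm{x}=\max_{j\in[m]}\ip{a_j}{x}
\]
for a given list $a_1,\dots,a_m$ that spans $\R^d$ and is closed under negation. We refer to the indices $j$ as \emph{facets}. Let $X\subset\R^d$ be a nonempty compact convex set of diameter at most $R$. A map $f:X\to X$ is a \emph{$(1-\gamma)$-contraction}, for $\gamma\in(0,1]$, if
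\[
  \norm{f(x)-f(x')}\le(1-\gamma)\norm{x-x'}\qquad\text{for all }x,x'\in X,
\]
and it is \emph{nonexpansive} if this holds with $\gamma=0$. A contraction has exactly one fixed point $x^*$. We call $x\in X$ an \emph{$\eps$-near} fixed point if $\norm{x-x^*}\le\eps$, and an \emph{$\eps$-approximate} fixed point if $\norm{f(x)-x}\le\eps$.

Iterating $f$ reaches an $\eps$-near fixed point after $O(\gamma^{-1}\log(R/\eps))$ steps, whatever the norm. The instances of interest have exponentially small $\gamma$, so the question is for which norms the dependence on $1/\gamma$ can be made polylogarithmic without paying exponentially in the dimension. For the Euclidean norm the ellipsoid method achieves this~\cite{HKS99}. For general norms the question is a major open problem (see, e.g.,~\cite{ACP26}).

Recent progress has come one norm at a time. Daskalakis, Farina, and Zhang~\cite{DFZ26} obtained polynomial time for $\ell_p$ with $p$ even. For $\ell_\infty$ on the cube, Soleymani and Farina~\cite{SF26} obtained quasipolynomial time. Polynomial time on the cube now follows from OpenAI's work on linear programming~\cite{Ope26}, as Fearnley explains~\cite{Fea26}.

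It may seem that the last two results cover all polyhedral norms, since $x\mapsto(\ip{a_j}{x})_j$ embeds the space isometrically in $\ell_\infty^m$. They do not. Both algorithms form query points by coordinatewise operations, such as shifts and medians. These leave the image of $X$, and in general there is no nonexpansive way back. Take the plane $L=\{x\in\R^3:x_1+x_2+x_3=0\}$, whose unit ball in $\ell_\infty^3$ is a hexagon. The point $-\frac12\one$ is at distance $\frac32$ from each of $(-2,1,1)$, $(1,-2,1)$, and $(1,1,-2)$. A nonexpansive retraction onto $L$ would have to send it to a point with all coordinates at most $-\frac12$, and $L$ has no such point. A contractive extension of $f$ to all of $\ell_\infty^m$ does exist~\cite{AP56}, but its formula minimizes an expression involving $f$ over all of $X$.

\paragraph{Result and consequences.}
We give a deterministic quasipolynomial algorithm for all polyhedral norms and all convex domains. It accesses $X$ through a routine $\Project$ that approximately minimizes a maximum of $m$ affine functions over $X$ (Section~\ref{sec:prelim}). When $X$ is a polytope, this is one linear program.

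\begin{theorem}\label{thm:main}
Let $f:X\to X$ be a $(1-\gamma)$-contraction in a polyhedral norm with $m$ facets, and let $0<\eps\le R/2$. Then $\Solve(f,\eps)$ returns an $\eps$-near fixed point of $f$. The number of evaluations of $f$, calls to $\Project$, and arithmetic operations is at most
\[
  \Bigl(m\log\frac{R}{\gamma\eps}\Bigr)^{C\log m},
\]
where $C$ is an absolute constant.
\end{theorem}

The usual damping argument extends this to $\gamma=0$.

\begin{corollary}\label{cor:nonexp}
If $f:X\to X$ is nonexpansive and $0<\eps\le R/2$, an $\eps$-approximate fixed point can be found deterministically at cost $(m\log(R/\eps))^{O(\log m)}$.
\end{corollary}

To our knowledge, no earlier algorithm for general polyhedral norms was even subexponential in $m$ and $\log(R/(\gamma\eps))$. The same holds for the $\ell_\infty$ norm on a general polytope. Our result has two limits. It is not polynomial, so on the cube it is slower than~\cite{Ope26,Fea26}. It also gives nothing useful for curved norms or for norms with exponentially many facets, so the question for arbitrary norms remains open.

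\paragraph{Applications.}
Theorem~\ref{thm:main} gives quasipolynomial time whenever $m$ is quasipolynomial in $d$. Examples are the sum of the $q$ largest absolute values of the coordinates, and the sum of $q$ norms with polynomially many facets each, for $q=\log^{O(1)}d$.

It also covers discounted dynamic programming over any polyhedral order. Let $\preceq$ be the order of a pointed cone $\{x:\ip{c_i}{x}\ge0\text{ for all }i\}$, and let $v$ satisfy $\ip{c_i}{v}=1$ for all $i$. Suppose that $F:\R^d\to\R^d$ preserves $\preceq$ and that $F(x+tv)=F(x)+(1-\gamma)tv$ for all $t\in\R$. Put $\norm{x}=\max_i|\ip{c_i}{x}|$. Applying $F$ to $x\preceq x'+\norm{x-x'}v$ shows that $F$ is a $(1-\gamma)$-contraction, so it maps the ball of radius $\norm{F(0)}/\gamma$ into itself. Bellman and Shapley operators are the case of the orthant.

Finally, our amplifier can play the role of the ellipsoid method in tropical convexity. A \emph{tropical halfspace} is a set $\{\sigma:\max_j(\sigma_j+\lambda_j)\le\max_j(\sigma_j+\mu_j)\}$ with $\lambda,\mu\in(\Z\cup\{-\infty\})^m$.

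\begin{corollary}\label{cor:tropical}
Let $m,n\ge2$ and $K\subseteq\Z^m$. Suppose that an oracle, given $y\in\Z^m$, either confirms that $y\in K$ or returns a tropical halfspace that contains $K$ and not $y$. With $(m\log n)^{O(\log m)}$ oracle calls and operations, one can find a point of $K\cap\{0,\dots,n\}^m$ or correctly report that there is none.
\end{corollary}

\section{Further Related Work}\label{sec:related}

Our starting point is the amplification idea of Soleymani and Farina~\cite{SF26}. They first build \emph{thin} labels, which are reliable only on the extremal coordinates of a hidden vector. They then strengthen the labels by a recursion whose guarantee is conditional on a budget for the near-extremal coordinates. Steps that respect a smaller budget are called light, the remaining heavy steps advance a multiplicative potential, and a vote produces the output. We follow this plan. Their amplifier needs labels that separate the largest coordinate from the smallest. We have no information about the smallest coordinate, so we need a different amplifier.

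The learner inside our amplifier borrows from the algorithm of OpenAI~\cite{Ope26}, in Fearnley's presentation~\cite{Fea26}. From there we take experts that each guess several coordinates and act on their highest-scoring guess, query points that minimize the weighted sum of positive scores, and a quantile threshold that exists only in the analysis. That algorithm relies on correct directions for errors of both signs, and it combines points by medians. The promotions and demotions that we use instead are modeled on Littlestone's Winnow~\cite{Lit88}. Halving a bound on the size of an unknown set is familiar from Parys's algorithm for parity games~\cite{Par19}. Answering a relaxed query with a best response is in the spirit of the ellipsoid-against-hope method~\cite{PR08}. Our proofs use none of these results as a black box.

If only evaluations of $f$ are counted, polynomial bounds are due to Chen, Li, and Yannakakis for $\ell_\infty$~\cite{CLY24}, and to Haslebacher, Lill, Schnider, and Weber for all $\ell_p$~\cite{HLSW25}. Those algorithms do not compute their query points efficiently. Running-time bounds for $\ell_\infty$ on the cube before~\cite{SF26} include the exponential bounds of~\cite{SS03,CLY26} and the subexponential bound of Feodorov and Haslebacher~\cite{FH26}. The $\ell_1$ ball has $2^d$ facets and is outside our range. See~\cite{CLY26} for that norm, and Fan and Kim~\cite{FK26} for a polynomial algorithm for the $\ell_1$-contractions that arise from \textsc{Arrival}.

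Polyhedral norms and cones are a standard setting in nonlinear Perron--Frobenius theory~\cite{LN12} and in control~\cite{Bla99}. Explicit systems of tropical inequalities are equivalent to mean-payoff games~\cite{AGG12}, and so are now solvable in polynomial time~\cite{Ope26,Fea26}. In Corollary~\ref{cor:tropical} the system may be exponentially large, and an adversary chooses which single violated inequality to reveal.

\section{Preliminaries and Notation}\label{sec:prelim}

We write $[m]=\{1,\dots,m\}$, and $\one$ for the all-ones vector. Vectors are compared coordinatewise, and $\log$ has base two. Note that $m\ge2d\ge2$. For $u\in\R^m$ and $z\in\R^d$ let
\[
  \varphi_u(z)=\max_{j\in[m]}\bigl(u_j-\ip{a_j}{z}\bigr).
\]
The routine $\Project(u,\delta)$ returns a point $z\in X$ with $\varphi_u(z)\le\min_X\varphi_u+\delta$. For a rational polytope it takes polynomial time by linear programming. For a convex body given by a separation oracle, with known inner and outer balls, it takes polynomial time by the ellipsoid method~\cite{GLS88}.

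The two notions of approximation are related in the standard way.

\begin{lemma}\label{lem:near}
For every $z\in X$ we have $\gamma\norm{z-x^*}\le\norm{z-f(z)}\le2\norm{z-x^*}$.
\end{lemma}
\begin{proof}
By the triangle inequality, $\norm{z-f(z)}$ and $\norm{z-x^*}$ differ by at most $\norm{f(z)-x^*}$, which is at most $(1-\gamma)\norm{z-x^*}$.
\end{proof}

We use one result from discrete convex analysis. A function $\Psi$ on the integer points of a box is \emph{$L^\natural$-convex} if, for all such points $y,y'$,
\begin{equation}\label{eq:midpoint}
  \Psi\bigl(\lceil (y+y')/2\rceil\bigr)+\Psi\bigl(\lfloor (y+y')/2\rfloor\bigr)\le\Psi(y)+\Psi(y'),
\end{equation}
where rounding is coordinatewise.

\begin{lemma}[{\cite[Chapters 7 and 10]{Mur03}}]\label{lem:murota}
An exact minimizer of a rational-valued $L^\natural$-convex function on a box in $\{0,\dots,n\}^m$ can be found deterministically with $\mathrm{poly}(m,\log n)$ evaluations, in time polynomial in $m$, $\log n$, and the bit length of the values.
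\end{lemma}

\section{Algorithm Overview}\label{sec:overview}

We describe $x^*$ by one integer per facet. Fix any point $c\in X$, for instance the output of one call to $\Project$, and set
\begin{equation}\label{eq:grid}
  \delta=\frac{\gamma^2\eps}{4},\qquad n=\Bigl\lceil\frac{2R}{\delta}\Bigr\rceil,\qquad
  o_j=\ip{a_j}{c}-R,\qquad
  \sigma_j=\Bigl\lceil\frac{\ip{a_j}{x^*}-o_j}{\delta}\Bigr\rceil .
\end{equation}
Since $|\ip{a_j}{x^*-c}|\le R$, the hidden vector $\sigma$ lies in the grid $G=\{0,\dots,n\}^m$.

The algorithm searches all of $G$, although most grid points describe no point of $X$. Given $y\in G$, the routine $\ThinLabel$ evaluates $f$ at the point of $X$ that fits $y$ best. Either that point is an $\eps$-near fixed point, or the evaluation yields a little information about $\sigma$. The routine $\Amplify$ chooses the queries so that the second outcome cannot occur every time. Algorithm~\ref{alg:solve} puts the two together.

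\begin{algorithm}[ht]
\caption{$\Solve(f,\eps)$}\label{alg:solve}
\KwIn{A $(1-\gamma)$-contraction $f:X\to X$ and a tolerance $\eps$.}
\KwOut{An $\eps$-near fixed point of $f$.}
Set $\delta$, $n$, and $o$ as in \eqref{eq:grid}\;
Run $\Amplify(0,\lfloor\log m\rfloor+1)$, with $\ThinLabel$ as $\Oracle$\;
As soon as a call to $\ThinLabel$ returns a point $z\in X$, stop and \KwRet $z$\;
\end{algorithm}

\subsection{Labels}

The information that we can extract has the following form.

\begin{definition}[Thin label]\label{def:thin}
An index $J\in[m]$ is a \emph{thin label} for $\sigma$ at $y$ if
\[
  \sigma_J-y_J<\max_{i\in[m]}(\sigma_i-y_i).
\]
\end{definition}

So a thin label names one coordinate whose error is not the largest. It is convenient to restate this in terms of translates of $\sigma$. A \emph{level} is a vector $s=\sigma-t\one$ with $t$ a nonnegative integer. The \emph{excess set} of a level $s$ over $y$ is
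\[
  E(s,y)=\{j\in[m]:s_j>y_j\}.
\]

\begin{remark}\label{rem:base}
If $J$ is a thin label at $y$ and $E(s,y)$ is empty, then $s_J-y_J<\max_i(s_i-y_i)\le0$. Thus a thin label lowers a valid upper bound on $s$ by one unit in one coordinate. If $y$ falls below $s$ in even one coordinate, this conclusion is lost.
\end{remark}

\subsection{Overview of the Amplification}

We strengthen Remark~\ref{rem:base} so that it tolerates exceptions. The call $\Amplify(p,e)$ returns an index $J$ with $s_J<p_J$ for every level $s$ that exceeds $p$ in fewer than $2^e$ coordinates. For $e=0$ a thin label suffices. For larger $e$, the call tries polynomially many points $y\ge p$ and labels each of them recursively with parameter $e-1$. Once $2^e>m$ the condition on $s$ is vacuous, and for $p=0$ and $s=\sigma$ the conclusion is false. The run must therefore have been interrupted by a near fixed point.

\section{Constructing Thin Labels}\label{sec:thin}

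The labeler compares how well $z$ and $f(z)$ fit the query. Since $z$ is nearly the best fit in $X$, the point $f(z)$ fits essentially no better. But $f(z)$ is closer to $x^*$. The facet on which $f(z)$ fits worst therefore cannot carry the largest error.

\begin{algorithm}[ht]
\caption{$\ThinLabel(y)$}\label{alg:thin}
\KwIn{A grid point $y\in G$.}
\KwOut{An $\eps$-near fixed point, or a thin label for $\sigma$ at $y$.}
$u\gets o+\delta y$\;
$z\gets\Project(u,\delta)$\;
\lIf{$\norm{f(z)-z}\le\gamma\eps$}{\KwRet the point $z$}
\KwRet an index $J$ that maximizes $u_J-\ip{a_J}{f(z)}$\;
\end{algorithm}

\begin{lemma}\label{lem:thin}
For every $y\in G$, $\ThinLabel(y)$ returns an $\eps$-near fixed point or a thin label for $\sigma$ at $y$.
\end{lemma}
\begin{proof}
A returned point is $\eps$-near by Lemma~\ref{lem:near}. Otherwise the same lemma gives $\norm{z-x^*}>\gamma\eps/2$, that is,
\begin{equation}\label{eq:far}
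  \gamma\norm{z-x^*}>2\delta .
\end{equation}
Let $\Delta_j=\ip{a_j}{x^*}-u_j$. By \eqref{eq:grid}, $\sigma_j-y_j=\lceil\Delta_j/\delta\rceil$.

Since $f(z)\in X$, the guarantee of $\Project$ gives $\varphi_u(f(z))\ge\varphi_u(z)-\delta$. By the choice of $J$,
\[
  \Delta_J=\ip{a_J}{x^*-f(z)}-\varphi_u(f(z))\le(1-\gamma)\norm{x^*-z}-\varphi_u(z)+\delta .
\]
Now choose $i$ with $\ip{a_i}{x^*-z}=\norm{x^*-z}$. Then
\[
  \Delta_i=\norm{x^*-z}-\bigl(u_i-\ip{a_i}{z}\bigr)\ge\norm{x^*-z}-\varphi_u(z).
\]
Subtracting and using \eqref{eq:far}, we get $\Delta_i-\Delta_J\ge\gamma\norm{x^*-z}-\delta>\delta$. Hence $\lceil\Delta_i/\delta\rceil\ge\lceil\Delta_J/\delta\rceil+1$, as required.
\end{proof}

\section{Amplifying Thin Labels}\label{sec:amplify}

From here on the map and the norm play no role, and we study the following game.

\begin{problem}[One-sided amplification game]\label{prob:game}
An adversary $\Oracle$ holds a secret vector $\sigma\in G=\{0,\dots,n\}^m$. On a query $y\in G$, it either concedes or returns a thin label for $\sigma$ at $y$. The goal is to make it concede.
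\end{problem}

\paragraph{A naive attempt.}
Start from $y=n\one$ and repeatedly lower the labeled coordinate by one. By Remark~\ref{rem:base}, $y$ remains an upper bound on $\sigma$, so $\Oracle$ concedes within $mn+1$ queries. This is too slow, as $n$ exceeds $1/\gamma$. Longer steps may overshoot, and no answer announces that this has happened. Moreover, the adversary may keep naming a few coordinates that lie far above $\sigma$, and stay silent about the rest.

\paragraph{Main result.}
The game can be won with polylogarithmic dependence on $n$.

\begin{theorem}\label{thm:game}
For all $m,n\ge2$, the deterministic procedure $\Amplify(0,\lfloor\log m\rfloor+1)$ makes $\Oracle$ concede. It uses $(m\log n)^{O(\log m)}$ queries and bit operations.
\end{theorem}

\subsection{Experts and Balanced Points}

We fix the parameters
\begin{equation}\label{eq:params}
\begin{gathered}
  \alpha=\frac1{4m},\qquad k=\lceil\log(16m)\rceil,\qquad M=(m(n+1))^k,\\
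  h=8m\lceil\log(2mM)\rceil,\qquad r=2mh+6 .
\end{gathered}
\end{equation}
An \emph{expert} is a sequence $\beta=((j_1,b_1),\dots,(j_k,b_k))$ of pairs in $[m]\times\{0,\dots,n\}$, with repetitions allowed. The pair $(j,b)$ stands for the guess $s_j=b$. There are $M$ experts. The \emph{score} of $\beta$ at $y\in G$ is
\[
  g_\beta(y)=\max_{l\in[k]}\,(b_l-y_{j_l}).
\]
We say that $\beta$ is \emph{active} at $y$ if $g_\beta(y)\ge1$. We say that it \emph{points to} $J$ at $y$ if $g_\beta(y)\ge0$ and the maximum is attained by some $l$ with $j_l=J$. Given positive weights $w_\beta$, let
\begin{equation}\label{eq:psi}
  \Psi_w(y)=\sum_\beta w_\beta\max\{0,g_\beta(y)\}+\sum_{j\in[m]}y_j .
\end{equation}
The first sum rewards raising $y$ above the guesses, and the second charges for doing so. A minimizer is balanced in the following sense.

\begin{lemma}\label{lem:balance}
Let $p\in G$, and let $y$ minimize $\Psi_w$ over $\{y\in G:y\ge p\}$.
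\begin{enumerate}[label={\normalfont(\roman*)}]
\item The experts active at $y$ have total weight at most $m$.
\item If $y_J>p_J$, the experts pointing to $J$ at $y$ have total weight at least $1$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), raise by one every coordinate of $y$ that is below $n$. Every guess with $b_l-y_{j_l}\ge1$ lies on a raised coordinate. So $\max\{0,g_\beta\}$ drops by one for each active expert and stays zero for the others. The second sum in \eqref{eq:psi} grows by at most $m$. Since $\Psi_w$ cannot decrease, (i) follows.

For (ii), lower $y_J$ by one, which is feasible. All scores are integers, so $\max\{0,g_\beta\}$ grows by one if $\beta$ points to $J$, and is unchanged otherwise. The second sum drops by one. Again $\Psi_w$ cannot decrease.
\end{proof}

\subsection{Algorithm}

Each call to $\Amplify$ (Algorithm~\ref{alg:amplify}) starts with fresh weights and runs for $r$ rounds. A round labels a balanced point $y\ge p$ recursively. If the label $J$ has $y_J=p_J$, it makes a claim about $p$ itself, and we record it as a vote. If $y_J>p_J$, it suggests that $y_J$ was raised too far, and we demote the experts responsible. In every round the active experts receive a small promotion.

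\begin{algorithm}[ht]
\caption{$\Amplify(p,e)$}\label{alg:amplify}
\KwIn{A point $p\in G$ and an integer $e\ge0$.}
\KwOut{An index satisfying Contract~\ref{con:main}. If $\Oracle$ ever concedes, all calls stop.}
\lIf{$e=0$}{\KwRet $\Oracle(p)$}
$w_\beta\gets1/M$ for every expert $\beta$; \ $V_j\gets0$ for every $j\in[m]$\;
\For{$r$ rounds}{
  $y\gets$ a minimizer of $\Psi_w$ over $\{y\in G:y\ge p\}$\;
  $J\gets\Amplify(y,e-1)$\;
  $w_\beta\gets(1+\alpha)w_\beta$ for every $\beta$ active at $y$\tcp*[r]{Promotion}
  \eIf{$y_J=p_J$}{
    $V_J\gets V_J+1$\tcp*[r]{Vote}
  }{
    $w_\beta\gets w_\beta/2$ for every $\beta$ pointing to $J$ at $y$\tcp*[r]{Demotion}
  }
}
\KwRet an index $j$ with the largest $V_j$\;
\end{algorithm}

The weights are never stored explicitly. Section~\ref{sec:cost} explains how to work with them.

\subsection{Correctness}

The induction is organized around the following guarantee.

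\begin{contract}\label{con:main}
If $\Amplify(p,e)$ returns $J$, then $s_J<p_J$ for every level $s$ with $|E(s,p)|<2^e$.
\end{contract}

The algorithm knows neither $\sigma$ nor the level. One returned index has to serve all eligible levels at once, and the proof uses this freedom when it applies the contract to recursive calls.

\begin{theorem}\label{thm:contract}
For all $p\in G$ and $e\ge0$, either $\Oracle$ concedes during $\Amplify(p,e)$, or the call returns an index satisfying Contract~\ref{con:main}.
\end{theorem}

The case $e=0$ is Remark~\ref{rem:base}. Consider a call with $e\ge1$ during which $\Oracle$ does not concede, and assume that all its recursive calls satisfy the contract. We show that many votes are cast and that few of them can be wrong. The first fact does not depend on the labels being correct.

\begin{lemma}\label{lem:votes}
At least $mh+1$ rounds cast a vote, and no expert ever has weight above $2m$.
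\end{lemma}
\begin{proof}
The total weight starts at $1$. By Lemma~\ref{lem:balance}(i), each promotion step adds at most $\alpha m=\frac14$. By Lemma~\ref{lem:balance}(ii), each demotion step removes at least $\frac12$. The total stays positive, so at most $2+r/2$ rounds demote. The other rounds vote, and there are at least $r/2-2=mh+1$ of them.

The weight of an expert grows only in a round in which it is active. By Lemma~\ref{lem:balance}(i) it starts such a round with weight at most $m$, so it never exceeds $(1+\alpha)m\le2m$.
\end{proof}

Now fix a level $s$ such that $E=E(s,p)$ has fewer than $2^e$ elements. Since every round has $y\ge p$, we have $E(s,y)\subseteq E$. Call a round \emph{light} if $|E(s,y)|<2^{e-1}$, and \emph{heavy} otherwise. In a light round the contract of the recursive call applies to $s$, so
\begin{equation}\label{eq:light}
  s_J<y_J .
\end{equation}
In particular, a vote cast in a light round satisfies $s_J<p_J$. The key step is to bound the number of other rounds.

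\begin{lemma}\label{lem:heavy}
At most $h$ rounds are heavy.
\end{lemma}
\begin{proof}
If $E$ is empty, every round is light. Otherwise, call an expert \emph{correct} if each of its guesses has the form $(j,s_j)$ with $j\in E$. These are legal guesses, because $0\le p_j<s_j\le n$ for $j\in E$. The correct experts thus correspond to the sequences in $E^k$. Let $\Lambda$ be the average of $\ln w_\beta$ over the correct experts. Initially $\Lambda=-\ln M$, and by Lemma~\ref{lem:votes} we always have $\Lambda\le\ln(2m)$.

\paragraph{Light rounds.}
A correct expert that points to $J$ would have $s_J-y_J\ge0$, contradicting \eqref{eq:light}. So no correct expert is demoted, and $\Lambda$ does not decrease.

\paragraph{Heavy rounds.}
Let $t$ be the $2^{e-1}$-th largest entry of $s-y$, counted with multiplicity. Since the round is heavy, $t\ge1$. Fewer than $2^{e-1}$ entries of $s-y$ are strictly larger than $t$, which means that the level $s-t\one$ satisfies $|E(s-t\one,y)|<2^{e-1}$. The contract of the recursive call, applied to this lower level, gives
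\begin{equation}\label{eq:heavy}
  s_J-y_J<t .
\end{equation}
Let $T=\{j:s_j-y_j\ge t\}$. Then $T\subseteq E(s,y)\subseteq E$ and $|T|\ge2^{e-1}>|E|/2$.

A correct expert with a guess on a coordinate in $T$ has score at least $t\ge1$. It is therefore active, and by \eqref{eq:heavy} it does not point to $J$. Its weight is multiplied by exactly $1+\alpha$. The correct experts with no guess in $T$ form a fraction at most $2^{-k}$ of all correct experts, and each of them keeps at least half of its weight. By \eqref{eq:params} we have $\alpha\le\frac18$ and $2^{-k}\le\frac\alpha4\le\frac1{32}$. Using $\ln(1+\alpha)\ge\alpha-\alpha^2/2\ge\frac{15}{16}\alpha$, we see that $\Lambda$ grows by at least
\[
  (1-2^{-k})\ln(1+\alpha)-2^{-k}\ln2\ \ge\ \frac{31}{32}\cdot\frac{15}{16}\,\alpha-\frac{\ln 2}{4}\,\alpha\ \ge\ \frac\alpha2=\frac1{8m}.
\]

The total growth of $\Lambda$ is at most $\ln(2mM)$, so the number of heavy rounds is at most $8m\ln(2mM)\le h$.
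\end{proof}

By Lemma~\ref{lem:votes}, the returned index $j$ has more than $h$ votes. By Lemma~\ref{lem:heavy}, at least one of them was cast in a light round, so $s_j<p_j$. The run of the algorithm does not depend on which level $s$ we fixed, so this holds for all eligible levels. Theorem~\ref{thm:contract} follows by induction on $e$.

\subsection{Complexity of $\Amplify$}\label{sec:cost}

The only costly step in a round is the minimization over $M$ experts, a number that is exponential in $\log n$. We first count experts that obey given comparisons. Call a \emph{difference system} in $q$ variables a set of inequalities $b_l-b_{l'}\le c_{ll'}$, where $0\le l,l'\le q$, $b_0=0$, and the $c_{ll'}$ are integers of absolute value $O(n)$. We keep only the tightest inequality for each ordered pair.

\begin{lemma}\label{lem:count}
The solutions in $\{0,\dots,n\}^q$ of a difference system can be counted in $2^{O(q^2)}\mathrm{poly}(\log n)$ bit operations.
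\end{lemma}
\begin{proof}
Add the inequalities $b_l-b_0\le n$, and count solutions in $\{0,\dots,2^\ell-1\}^q$, where $\ell=\lceil\log(n+1)\rceil$. Write $b=2b'+\xi$ with $\xi\in\{0,1\}^q$, and put $\xi_0=0$. For each $\xi$, the vector $b'$ has $\ell-1$ bits per coordinate and must satisfy the difference system with constants
\[
  c'_{ll'}=\lfloor(c_{ll'}-\xi_l+\xi_{l'})/2\rfloor\in\bigl[c_{ll'}/2-1,\ c_{ll'}/2+1/2\bigr].
\]
Recurse until no bits remain, and then check whether the zero vector is a solution. By induction, after $i$ steps each constant lies in $[c_{ll'}/2^i-2,\ c_{ll'}/2^i+1]$, so it takes at most four values. At most $4^{(q+1)^2}$ distinct systems therefore occur at each depth, and memoization gives the bound.
\end{proof}

\begin{lemma}[Cost of a round]\label{lem:round}
In every round, a minimizer of $\Psi_w$ over $\{y\in G:y\ge p\}$ can be computed from the earlier points and labels of the same call in $(m\log n)^{O(\log m)}$ bit operations.
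\end{lemma}
\begin{proof}
We check that $\Psi_w$ is $L^\natural$-convex, and then show how to evaluate it.

The quantity $\max\{0,g_\beta(y)\}$ is the least integer $v\ge0$ with $y_{j_l}+v\ge b_l$ for all $l$. Let $v$ and $v'$ be its values at $y$ and $y'$. For integers $A,B,b$ with $A+B\ge2b$ we have $\lceil A/2\rceil+\lfloor B/2\rfloor\ge b$, and the same holds with the roundings exchanged. Hence the value at $\lceil(y+y')/2\rceil$ is at most $\lfloor(v+v')/2\rfloor$, and the value at $\lfloor(y+y')/2\rfloor$ is at most $\lceil(v+v')/2\rceil$. These add up to $v+v'$. So every term of \eqref{eq:psi} satisfies \eqref{eq:midpoint}, the linear ones with equality. By Lemma~\ref{lem:murota}, it remains to evaluate $\Psi_w$ at a given $y$.

Enumerate the $m^k$ index sequences $(j_1,\dots,j_k)$, and fix one. Consider the affine functions of $b=(b_1,\dots,b_k)$ given by
\[
  b_l-\bar y_{j_l}\qquad\text{and}\qquad(b_l-\bar y_{j_l})-(b_{l'}-\bar y_{j_{l'}})\quad(l<l'),
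\]
where $\bar y$ ranges over $y$ and the points of the earlier rounds. There are at most $H=rk^2$ such functions. Their signs determine in which earlier rounds the expert was active and where it pointed, and hence they determine its weight. They also determine whether $g_\beta(y)\ge1$, and which guess attains the score.

A family of $H$ affine functions on $\R^k$ realizes at most $\sum_{i\le k}\binom Hi2^i\le(2H+1)^k$ sign patterns. The integer points with a given pattern are the solutions of a difference system. We can therefore list the patterns that occur in $\{0,\dots,n\}^k$ by adding one function at a time and discarding empty patterns with Lemma~\ref{lem:count}.

On each pattern the weight is constant, and $\max\{0,g_\beta(y)\}$ is either identically zero or equal to $b_l-y_{j_l}\ge1$ for a fixed $l$. In the second case, its sum over the pattern is the number of solutions after adding a variable $v$ with $1\le v\le b_l-y_{j_l}$. This is again a difference system, so Lemma~\ref{lem:count} computes the sum.

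All weights are rationals with the common denominator $M(8m)^r$, so every number involved has $\mathrm{poly}(m,\log n)$ bits. One evaluation thus costs $m^k(2H+1)^k2^{O(k^2)}\mathrm{poly}(m,\log n)$ bit operations. Since $k=O(\log m)$ and $r=O(m^2\log m\log(mn))$, this is $(m\log n)^{O(\log m)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:game}]
Let $D=\lfloor\log m\rfloor+1$. The level $s=\sigma$ satisfies $|E(\sigma,0)|\le m<2^D$. If $\Amplify(0,D)$ returned an index $J$, Theorem~\ref{thm:contract} would give $\sigma_J<0$, which is false. So $\Oracle$ concedes.

Whatever the answers are, the recursion has depth $D$ and branching $r$. It makes at most $r^D$ queries and performs at most $2r^D$ rounds. Since $r^D=(m\log n)^{O(\log m)}$, Lemma~\ref{lem:round} gives the stated bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tropical}]
Run $\Amplify(0,D)$, and pass each query $y\in G$ to the separation oracle. If it confirms that $y\in K$, output $y$. Otherwise it returns $\lambda,\mu$ with $\max_j(y_j+\lambda_j)>\max_j(y_j+\mu_j)$. Answer with an index $J$ that attains the left-hand side, so that $\lambda_J$ is finite. Every $\sigma\in K$ satisfies
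\[
  \sigma_J+\lambda_J\le\max_j(\sigma_j+\mu_j)\le\max_j(\sigma_j-y_j)+\max_j(y_j+\mu_j)<\max_j(\sigma_j-y_j)+y_J+\lambda_J .
\]
So $J$ is a thin label at $y$ for every $\sigma\in K$. If the run ends without a confirmation, Theorem~\ref{thm:game} shows that $K\cap G$ is empty.
\end{proof}

\subsection{Complexity of $\Solve$}

It remains to combine the labeler with the amplifier.

\begin{restated}
Let $f:X\to X$ be a $(1-\gamma)$-contraction in a polyhedral norm with $m$ facets, and let $0<\eps\le R/2$. Then $\Solve(f,\eps)$ returns an $\eps$-near fixed point of $f$. The number of evaluations of $f$, calls to $\Project$, and arithmetic operations is at most $\bigl(m\log\frac{R}{\gamma\eps}\bigr)^{C\log m}$, where $C$ is an absolute constant.
\end{restated}

\begin{proof}
By Lemma~\ref{lem:thin}, $\ThinLabel$ is a legal adversary in Problem~\ref{prob:game} for the vector $\sigma$ of \eqref{eq:grid}, where conceding means returning an $\eps$-near fixed point. By Theorem~\ref{thm:game} it concedes within $(m\log n)^{O(\log m)}$ queries and operations. Each query costs one call to $\Project$, one evaluation of $f$, and $O(md)=O(m^2)$ arithmetic operations. Finally, $n=\lceil8R/(\gamma^2\eps)\rceil$ and $R/(\gamma\eps)\ge2$, so $\log n=O(\log(R/(\gamma\eps)))$.
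\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nonexp}]
Take $c\in X$ and $\gamma=\eps/(2R)$. By convexity, $\tilde f=(1-\gamma)f+\gamma c$ maps $X$ into $X$, and it is a $(1-\gamma)$-contraction. Let $z=\Solve(\tilde f,\eps/4)$. By Lemma~\ref{lem:near},
\[
  \norm{f(z)-z}\le\norm{f(z)-\tilde f(z)}+\norm{\tilde f(z)-z}\le\gamma R+\eps/2=\eps .
\]
The cost bound follows because $\log(4R/(\gamma\eps))=O(\log(R/\eps))$.
\end{proof}

\begin{remark}
The proof of Theorem~\ref{thm:main} uses only the inequality $\norm{f(z)-x^*}\le(1-\gamma)\norm{z-x^*}$, and it uses convexity of $X$ only to implement $\Project$. The theorem therefore holds for any self-map, continuous or not, for which $\norm{\cdot-x^*}$ is a Lyapunov function with this rate. It holds on any compact domain that contains $x^*$ and admits $\Project$.
\end{remark}

\end{document}
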